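# The Vlasov–Poisson–Boltzmann system with diffuse reflection, without convexity or a sign condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness for large data of the Vlasov–Poisson–Boltzmann system with diffuse reflection in an arbitrary bounded $C^3$ domain, with an arbitrary Lipschitz external field. The solution satisfies a weighted $W^{1,\infty}$ estimate. It is unique among all weak solutions bounded by a Gaussian. Without external field, solutions near the Maxwellian are global and converge exponentially. The main tool is an estimate showing that the backward exit time, although discontinuous, becomes Lipschitz after integration in velocity.

## 1. Introduction

### 1.1. The problem

Let $\Omega\subset\mathbb R^3$ be a bounded connected $C^3$ domain with outer normal $n$. Let $\gamma_+,\gamma_-,\gamma_0$ be the subsets of $\partial\Omega\times\mathbb R^3$ on which $n\cdot v$ is positive, negative and zero. Put
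$$\mathcal D=(\Omega\times\mathbb R^3)\cup\gamma_+,\qquad \mu=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad M=\sqrt{2\pi}\,\mu .$$
We study
$$\partial_tF+v\cdot\nabla_xF+E[F]\cdot\nabla_vF+\nu[F]F=G[F],\qquad F|_{\gamma_-}=MJ[F],\qquad F(0)=F_0. \tag{1.1}$$
Here $J[F]=\int_{n\cdot v>0}F\,n\cdot v\,dv$ is the outgoing flux. The field is
$$E[F]=E_{\rm ext}-\kappa\nabla\phi[F],\qquad -\Delta\phi[F]=\rho-\bar\rho,\qquad \partial_n\phi[F]=0,$$
where $\rho=\int F\,dv$, $\bar\rho$ is its mean over $\Omega$, and $\kappa\in\{0,1\}$. The field $E_{\rm ext}$ is bounded, Borel, and Lipschitz in $x$ uniformly in $t$.

The collision terms are $G[F]=Q^+(F,F)$ and $\nu[F]$. With $p=((u-v)\cdot\omega)\omega$,
$$Q^+(F_1,F_2)(v)=\iint \mathsf B\,F_1(u-p)F_2(v+p)\,d\omega\,du,\qquad \nu[F](v)=\iint\mathsf B\,F(u)\,d\omega\,du .$$
We assume $\mathsf B=|v-u|^\beta q\big(\omega\cdot\frac{v-u}{|v-u|}\big)$ with $0\le\beta\le1$ and $0\le q(z)\le C|z|$.

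A *weak solution* is a measurable function on $[0,T]\times\mathcal D$ with $0\le F\le Ae^{-\theta|v|^2}$ for some $A,\theta>0$. It satisfies (1.1) when tested against $C_c^1([0,T)\times\bar\Omega\times\mathbb R^3)$, with outgoing trace $F|_{\gamma_+}$.

### 1.2. Previous results

Guo, Kim, Tonon and Trescases [10] proved weighted $C^1$ estimates in strictly convex domains when there is no field. Cao [3, Theorem 4] proved local well-posedness and a weighted $W^{1,\infty}$ estimate for (1.1). He assumed that $\Omega$ is **strictly convex** and that the **sign condition** $E_{\rm ext}\cdot n\ge C_E>0$ holds.

For $E_{\rm ext}=0$, Cao, Kim and Lee [4] constructed unique global solutions near $\mu$ in strictly convex domains, with weighted $W^{1,p}$ estimates for $3<p<6$. They describe the problem in general domains as open. Later work treats generalized diffuse reflection [6] and soft potentials with inflow [13]. Most recently, Chen and Jin [5] obtained stationary solutions and their stability for inflow data, under the sign condition. All these works assume convexity.

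In non-convex domains, discontinuities form and propagate into the interior [12]. Without a field, global solutions near $\mu$ [9] and BV estimates [11] are known. With a self-consistent field, renormalized solutions exist [15], but no uniqueness is asserted for them. I know of no uniqueness theorem for (1.1) in a non-convex domain. The obstruction is that the stability proofs in [3, 4] need $\nabla_vF\in L^3_xL^{1+\delta}_v$, which excludes jumps.

### 1.3. Results

Fix $d\in C^2(\mathbb R^3)$ that is positive in $\Omega$, negative outside $\bar\Omega$, equal to the signed distance near $\partial\Omega$, and constant near infinity. Put
$$m(x)=|d(x)|^{-1/2},\qquad \alpha(x,v)=|d(x)|^{1/2}+|v\cdot\nabla d(x)| .$$
We assume that $F_0\ge0$ is continuous on $\bar\Omega\times\mathbb R^3$, locally Lipschitz in the interior, and satisfies
$$F_0+\alpha|\nabla_{x,v}F_0|\le A_0e^{-\theta_0|v|^2},\qquad F_0=MJ[F_0]\ \text{ on }\gamma_-. \tag{I}$$

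Fields are extended to $\mathbb R^3$ by a fixed linear operator that is bounded for the supremum and Lipschitz norms. Let $Z(s)=(X(s),V(s))$ solve $\dot X=V$, $\dot V=E(s,X)$, $Z(t)=(x,v)\in\mathcal D$. With $\sup\emptyset=0$, define the entry time and the weight
$$s_b=\sup\{s\in[0,t):X(s)\notin\Omega\},\qquad \alpha_*(t,x,v)=\min\Big\{1,\min_{s_b\le s\le t}\alpha(Z(s))\Big\}.$$
The weight $\alpha_*$ vanishes only when $Z(s_b)\in\gamma_0$.

**Theorem 1.** Let $0<\vartheta<\theta<\theta_0<1/2$ and assume (I). There are $T>0$ and a weak solution $0\le F\le Ce^{-\theta|v|^2}$ on $[0,T]$, with $E[F]$ Lipschitz in $x$, having the following properties.

(a) *Uniqueness and stability.* Every weak solution $\tilde F$ on $[0,T]$, with any initial datum $\tilde F_0$, satisfies
$$\operatorname*{ess\,sup}_{t,x}\int|F-\tilde F|\,dv\le \tilde C\,\|e^{\vartheta|v|^2}(F_0-\tilde F_0)\|_\infty .$$
The constant $\tilde C$ depends on $\tilde F$ only through its Gaussian bound.

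(b) *Weighted $W^{1,\infty}$ estimate.* $F(t)$ is locally Lipschitz on the set $\{\alpha_*>0\}$, which is open and has full measure in $\Omega\times\mathbb R^3$. Almost everywhere,
$$\alpha_*|\nabla_{x,v}F|\le Ce^{Ct}e^{-\vartheta|v|^2}.$$

(c) *Regularity across the singular set.* For $x,x'\in\Omega$ and $|b|\le1$,
$$\int|F(t,x',v+b)-F(t,x,v)|\,dv\le Ce^{Ct}(|x-x'|+|b|)(m(x)+m(x')).$$
In particular $F(t)\in BV(\Omega\times\mathbb R^3)$ and $\rho(t)\in C^{1/2}(\bar\Omega)$. Moreover $J[F]$ is Lipschitz on $[0,T]\times\partial\Omega$.

**Theorem 2.** Let $E_{\rm ext}=0$, $q>0$ a.e., $\theta=\theta_0\in(1/4,1/2)$ and $0<\vartheta<\theta$. For every $A_0$ there is $\varepsilon_0>0$ with the following property. If (I) holds, $\iint(F_0-\mu)=0$, and
$$\varepsilon:=\|e^{\theta|v|^2}(F_0-\mu)\|_\infty\le\varepsilon_0,$$
then (1.1) has a global weak solution with
$$\|e^{\theta|v|^2}(F(t)-\mu)\|_\infty\le C\varepsilon e^{-ct}.$$
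Properties (a)–(c) hold on every interval $[0,T]$, with $C$ in (b) and (c) independent of $T$.

**Corollary 3.** (i) Under the hypotheses of [3, Theorem 4], for compatible data, (I) holds and Cao's weight satisfies $\alpha_{\rm Cao}\le C\langle v\rangle\alpha_*$. Thus (b) contains his $W^{1,\infty}$ estimate.

(ii) In either theorem, suppose $\Omega$ is convex, not necessarily strictly, and $E_{\rm ext}\cdot n\ge0$. Then, a.e. on $\{s_b>0\}$,
$$|n(X(s_b))\cdot V(s_b)|\,|\nabla_{x,v}F|\le Ce^{Ct}\langle v\rangle e^{-\vartheta|v|^2}.$$

Theorem 1 removes both convexity and the sign condition from [3, Theorem 4]. It also removes the assumptions $\partial_tE_{\rm ext}\in L^\infty$ and $\nabla_vF_0\in L^3$, and it enlarges the uniqueness class. Theorem 2 removes convexity from the global theory of [4], and Corollary 3(ii) is a $p=\infty$ estimate with the weight of [4]. Our hypothesis on $\nabla F_0$ is pointwise and need not be small, whereas that of [4] is a small weighted $L^p$ norm, so those two classes of data are not nested.

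**Method.** We do not differentiate the equation. Instead we compare nearby characteristics, whose entry times may be far apart. The complement of $\Omega$ satisfies a cone condition, and $v\mapsto X(s)$ is close to a dilation. Hence the velocities for which one characteristic has left $\Omega$ and the other has not form a thin set (Lemma 4). This one fact yields regularity, contraction and uniqueness.

The slicing in Lemma 4 adapts the classical argument that a cone condition gives finite perimeter. The change of variables $v\mapsto X(s)$ is used as in [9]. From [4] we take the idea of interpolating exponential decay against exponential growth to make $\nabla^2\phi$ decay and so control the flow for all time.

## 2. Preliminaries

### 2.1. Standard facts

**(F1) Linear transport** ([1, 2]; see also [3, §2]). Let $E$ be bounded and uniformly Lipschitz in $x$. Let $0\le\nu\le C\langle v\rangle$, let $J$ be bounded, and let $G,F_0$ be bounded by Gaussians, all these functions being Borel. Define $U(t,x,v)=u(t)$, where
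$$\dot u+\nu(s,Z)u=G(s,Z),\qquad u(s_b)=\begin{cases}F_0(Z(0)),&s_b=0,\\ M(V(s_b))J(s_b,X(s_b)),&s_b>0.\end{cases} \tag{2.1}$$
Then $U$ is a weak solution of the linear problem with these data and incoming value $MJ$. Almost every characteristic avoids $\gamma_0$. Both statements follow from the area formula, because the map $(t,x,v)\mapsto Z(0)$ on $(0,T)\times\partial\Omega\times\mathbb R^3$ has Jacobian $|n\cdot v|$.

**(F2) Traces** [14]. Let $E\in L^\infty_tW^{1,4}_x$. If $f$ and $(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)f$ are bounded by Gaussians, then $f$ has traces and Green's formula holds for $f^2$. In particular, for such $E$ the linear problem in (F1) has at most one Gaussian-bounded weak solution.

**(F3) Velocity averaging** [7]. Suppose $(\partial_t+v\cdot\nabla_x)h_k=H_k+\nabla_v\cdot H_k'$, with $h_k,H_k,H'_k$ bounded in $L^2$. Then $\int h_k\psi\,dv$ is relatively compact in $L^2_{\rm loc}$ for every $\psi\in C_c^\infty(\mathbb R^3)$.

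**(F4) Elliptic estimates.** The $W^{2,p}$ and Schauder estimates, with interpolation, give for $0<\sigma\le1$
$$\|\nabla\phi\|_\infty+\|\nabla\phi\|_{W^{1,4}}\le C\|\rho-\bar\rho\|_\infty,\qquad \|\nabla^2\phi\|_\infty\le C_\sigma\|\rho-\bar\rho\|_\infty^{1-\sigma}\|\rho\|_{C^{1/2}}^\sigma .$$

**(F5) Paths.** In a bounded connected Lipschitz domain, any two points $z,z'$ of the closure are joined by a path of length $L\le C|z-z'|$ whose point at arclength $l$ lies in the domain at distance at least $c\min(l,L-l)$ from the boundary. Consequently, $|\nabla f|\le m$ in $\Omega$ implies
$$|f(x)-f(x')|\le C\min\{|x-x'|^{1/2},\ |x-x'|\,m(x)\}. \tag{2.2}$$
For the second bound, use the straight segment if $|x-x'|\le c\,d(x)$ and the first bound otherwise.

### 2.2. Collision terms and initial data

In Sections 2–5 we fix $0<\vartheta<\theta<1/2$ and $A$, and assume (I) with $(A,\theta)$ in place of $(A_0,\theta_0)$. We write $w=e^{\vartheta|v|^2}$. The symbol $\theta'$ denotes a number in $(\vartheta,\theta)$ that may decrease from line to line. Set
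$$\|g\|_{\mathcal K}=\sup_{a\in\mathbb R^3}\int_{B(a,1)}\frac{|g(v)|}{|v-a|}\,dv .$$

**Lemma 1.** If $|f|\le e^{-\theta|v|^2}$, then
$$w|Q^+(f,g)|+w|Q^+(g,f)|+\langle v\rangle^{-1}|\nu[g]|+\int\langle u\rangle|g|\,du\le C\|wg\|_{\mathcal K}.$$
This holds for any pair $0<\vartheta<\theta$.

*Proof.* We use Carleman's representation. Write $u-v=p+p_*$ with $p_*\perp p$. Then $d\omega\,du=2|p|^{-2}dp_*dp$ and $\mathsf B\le C|p||p+p_*|^{\beta-1}$. The measure $|p|^{-1}dp_*dp$ is symmetric in $p$ and $p_*$. So both gain terms are at most
$$C\int\frac{|g(v+p)|}{|p|}\int_{p^\perp}|p_*|^{\beta-1}e^{-\theta|v+p_*|^2}dp_*\,dp\le C\int\frac{|g(v+p)|}{|p|}e^{-\theta(v\cdot p)^2/|p|^2}dp. \tag{2.3}$$
Completing the square gives
$$\vartheta(|v|^2-|v+p|^2)-\theta(v\cdot p)^2/|p|^2\le-\vartheta(1-\vartheta/\theta)|p|^2 .$$
Covering $\mathbb R^3$ by unit balls now gives the bound for $Q^+$. The same covering gives the other two bounds. ∎

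**Lemma 2.** Let $z=(x,v)\in\mathbb R^6$ and $z_i=(x_i,v_i)\in\bar\Omega\times\mathbb R^3$, with $|z_i-z|\le r$ and $|v_i-v|\le1$ for $i=1,2$. Then
$$|F_0(z_1)-F_0(z_2)|\le Ce^{-\theta'|v|^2}\frac{r}{\sqrt r+\alpha(z)} .$$

*Proof.* Join $z_1$ to $z_2$ by a path as in (F5) in $\Omega\times B(v,2)$. We omit the factor $Ce^{-\theta'|v|^2}$. Integrating (I) along the path gives the bound $\sqrt r$.

Along the path, $d$ and $v\cdot\nabla d$ differ from their values at $z$ by at most $C_1r$ and $C_1\langle v\rangle r$ respectively. If $|d(x)|\ge2C_1r$, integrating (I) gives $r/\sqrt{|d(x)|}$. Otherwise this bound follows from the bound $\sqrt r$. If $|v\cdot\nabla d(x)|\ge2C_1\langle v\rangle r$, integrating (I) gives $r/|v\cdot\nabla d(x)|$. Otherwise this bound follows from the bound on $F_0$ itself. Take the smallest of the three bounds. ∎

## 3. Geometry of characteristics

Our working hypothesis on the field is
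$$\int_0^T\big(\|E(t)\|_\infty+(1+t)\operatorname{Lip}E(t)\big)\,dt\le\tfrac15. \tag{H}$$
A *comparison field* is a bounded field $E'$, uniformly Lipschitz in $x$, with $\int_0^T\|E'\|_\infty dt\le1/2$. In particular $E$ is one. Constants may depend on the supremum norms of the fields, but not on $T$ or on $\operatorname{Lip}E'$.

**Lemma 3.** Assume (H), and let $Z'$ be a characteristic of a comparison field $E'$. Let $0\le s<t$.

(a) With $e=|V(t)-V'(t)|+\int_s^t\|E-E'\|_\infty$,
$$\sup_{[s,t]}|X-X'|\le\tfrac54\big(|X(t)-X'(t)|+(t-s)e\big),\qquad |V-V'|(s)\le e+\sup_{[s,t]}|X-X'| .$$

(b) For fixed $(t,x)$, $\ |X(s;u)-X(s;v)+(t-s)(u-v)|\le\frac14(t-s)|u-v|$.

(c) For fixed $(t,x)$, $\ \|m(X(s;\cdot))\|_{\mathcal K}\le C(1+(t-s)^{-1/2})$.

The next two statements hold for the characteristics of any comparison field.

(d) If $X([s,t])\subset\bar\Omega$, then $\int_s^t\langle V\rangle\le C(1+t-s)$ and $\big||v|^2-|V(s)|^2\big|\le C(1+t-s)\sup_{[s,t]}\|E\|_\infty$.

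(e) We have $\big|\frac{d^2}{ds^2}d(X(s))\big|\le C\langle v\rangle^2$. Hence, if $(x,v)\in\gamma_+$ and $s_b>0$, then $n\cdot v\le C\langle v\rangle^2(t-s_b)$.

*Proof.* The difference $\xi=X-X'$ satisfies
$$\xi(s)=\xi(t)-(t-s)\dot\xi(t)+\int_s^t(\sigma-s)\ddot\xi\,d\sigma,\qquad|\ddot\xi|\le|\xi|\operatorname{Lip}E+\|E-E'\|_\infty .$$
Since $\int\sigma\operatorname{Lip}E\,d\sigma\le1/5$, part (a) follows. Inserting (a) into the integral gives (b).

Put $\tau=t-s$. By (b), the map $v\mapsto X(s;v)$ is injective, has Jacobian at least $(3\tau/4)^3$, and sends a unit ball into a ball of radius $2\tau$. Every ball $B_r$ of radius $r$ satisfies $\int_{B_r}|d|^{-5/6}\le C(r^3+r^{3-5/6})$. Therefore $\int_{B(a,1)}m(X(s))^{5/3}dv\le C(1+\tau^{-5/6})$. Hölder's inequality with $|v-a|^{-1}\in L^{5/2}(B(a,1))$ gives (c).

On a time interval of length at most one spent in $\bar\Omega$, we have $\int|V|\le\operatorname{diam}\Omega+\|E\|_\infty$, as in [3, Lemma 1]. Summing over such intervals gives (d). Finally, (e) follows from $|V(s)-v|\le1/2$ and Taylor's formula. ∎

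We now compare two families of characteristics indexed by $v$ in a unit ball $B=B(a,1)$. The family $Z(\cdot;v)$ belongs to $E$ and ends at $(t,x,v)$. The family $Z'(\cdot;v)$ belongs to a comparison field and ends at $(t',x',v+b)$, with $t'\le t$. We only consider $v$ for which both endpoints lie in $\mathcal D$.

Let $s_-(v)\le s_+(v)$ be the two entry times in increasing order, and put
$$S(s)=\{v\in B:\ s_-(v)<s\le s_+(v)\}.$$
A *witness* for $v\in S(s)$ is a time $\sigma\in[s,t')$ at which the characteristic with the later entry time is not in $\Omega$. If $s_+(v)<t'$, then $s_+(v)$ is a witness.

**Lemma 4 (thin shadows).** Assume (H). Let $S\subset S(s)$ be Borel. Suppose each $v\in S$ has a witness $\sigma(v)$, Borel in $v$, such that
$$\sup_{u\in B}|X(\sigma(v);u)-X'(\sigma(v);u)|\le(t-\sigma(v))\,\ell(v).$$

(i) If $\ell$ is constant, then $\displaystyle\int_S\frac{dv}{|v-a|}\le C(1+t-s)\,\ell$.

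(ii) If $n$ is a unit vector, $\ell(v)=\ell_0/(n\cdot v)$, and $n\cdot v\ge\sqrt{\ell_0}$ on $S$, then $\displaystyle\int_Sn\cdot v\,dv\le C(1+t-s)\,\ell_0$.

*Proof.* There are $r_0>0$ and finitely many unit vectors such that every $p\notin\Omega$ admits one of them, $e$, with
$$\bar B(p+re,r/2)\cap\Omega=\emptyset\qquad(0<r\le r_0). \tag{3.1}$$
Indeed, near $\partial\Omega$ choose $e$ with $\nabla d(p)\cdot e\le-3/4$ and use Taylor's formula. Away from $\partial\Omega$ any $e$ works.

Split $S$ according to which family enters later. Call that family $Y$ and the other $\hat Y$. Split again according to the vector $e$ assigned to $p(v)=Y(\sigma(v);v)$. Finally cut by slabs orthogonal to $e$ of thickness $r_0/(t-s)$. This produces at most $C(1+t-s)$ Borel pieces.

Suppose $v$ and $u=v-le$, with $l>0$, lie in the same piece. Write $\sigma=\sigma(v)$ and $\tau=t-\sigma$, so that $\tau l\le r_0$. Lemma 3(b) and the hypothesis give
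$$|\hat Y(\sigma;u)-p(v)-\tau le|\le\tau\ell(v)+\tau l/4 .$$
But $\hat Y(\sigma;u)\in\Omega$, because $s_-(u)<s\le\sigma<t'$. By (3.1), the left side exceeds $\tau l/2$. Hence
$$l<4\ell(v). \tag{3.2}$$

In case (i), each line parallel to $e$ meets the piece in a set of measure at most $4\ell$. Bound $|v-a|$ from below by its component orthogonal to $e$ and integrate over the unit disc. The piece contributes at most $8\pi\ell$.

In case (ii), fix such a line and a point $v$ of the piece on it. By (3.2), the points $u=v-le$ of the piece with $l>0$ satisfy $l<4\ell_0/(n\cdot v)\le4n\cdot v$. So they satisfy $n\cdot u\le5n\cdot v$, and the integral of $n\cdot u$ over them is at most $20\ell_0$. Let $v\cdot e$ tend to its supremum on the line, and integrate over lines. ∎

## 4. Comparison along two characteristics

From now on functions are Borel and defined at every point of $[0,T]\times\mathcal D$. For $\Lambda\ge1$, let $N=N(F)$ and $N_b=N_b(F)$ be the least constants such that
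$$\big\|w\,(F(t,x',\cdot+b)-F(t,x,\cdot))\big\|_{\mathcal K}\le Ne^{\Lambda t}(|x-x'|+|b|)(m(x)+m(x')),$$
$$|J[F](t,y)-J[F](t',y')|\le N_be^{\Lambda\max(t,t')}(|t-t'|+|y-y'|)$$
for all $x,x'\in\Omega$, $|b|\le1$ and $y,y'\in\partial\Omega$. Subdividing the time interval gives
$$|J[F](t,y)-J[F](t',y)|\le N_b\int_{t'}^te^{\Lambda s}ds\qquad(t'\le t). \tag{4.1}$$

**Lemma 5.** Let $0\le F\le Ae^{-\theta|v|^2}$, $G=G[F]$ and $\nu=\nu[F]$. Then $\|\rho(t)\|_{C^{1/2}}\le C(1+N)e^{\Lambda t}$. For $z,z'\in\Omega\times\mathbb R^3$ with $|v-v'|\le1$,
$$w(v)|G(t,z)-G(t,z')|+\langle v\rangle^{-1}|\nu(t,z)-\nu(t,z')|\le C(1+N)e^{\Lambda t}m(x)|z-z'| .$$

*Proof.* Both $Q^+$ and $\nu$ commute with translations in $v$. So Lemma 1 gives the estimate when $x=x'$. It also gives
$$w|\nabla_xG|+\langle v\rangle^{-1}|\nabla_x\nu|+|\nabla\rho|\le CNe^{\Lambda t}m .$$
Change $v$ to $v'$ first, and then change $x$ to $x'$ using (2.2). This proves the claims for $\rho$ and $\nu$. It proves the claim for $G$ when $|v-v'|\le\langle v\rangle^{-1}$, since then $w(v)\le Cw(v')$. In the remaining case use $G\le C\langle v\rangle e^{-\theta|v|^2}$ and $m\ge c$. ∎

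If $N<\infty$, then $E[F]$ is Lipschitz in $x$ by (F4). We may therefore define $\Phi F$ by (2.1), with data $E[F],\nu[F],G[F],J[F],F_0$. We call $F$ *admissible* if:

- $F(0)=F_0$ and $N,N_b<\infty$;
- $E[F]$ satisfies (H);
- both $F$ and $\Phi F$ lie between $0$ and $Ae^{-\theta|v|^2}$.

Let $F$ be admissible, and let $Z$ be the characteristic of $E[F]$ ending at $(t,x,v)$. Let $Z'$ be a characteristic of a comparison field ending at $(t',x',v')$, with $t'\le t$ and $|v-v'|\le1/4$. Let $u$ and $u'$ solve (2.1) along $Z$ and $Z'$, **both with the data** $\nu[F],G[F],J[F],F_0$.

**Lemma 6.** Suppose $s_+\le t'$ and $|Z(s)-Z'(s)|\le\epsilon(s)$ on $[0,t']$. Then
$$w(v)|u(t)-u'(t')|\le Ce^{-c|v|^2}(t-t'+I_1+I_2+I_3)+CI_4,$$
where, with $r=s_++\epsilon(0)$,
$$I_1=(1+N_b)\int_{s_-}^{s_+}e^{\Lambda s}ds,\qquad I_2=\mathbf 1_{s_->0}(1+N_b)e^{\Lambda s_-}\epsilon(s_-),$$
$$I_3=\mathbf 1_{s_-=0}\frac r{\sqrt r+\alpha(Z(0))},\qquad I_4=(1+N)\int_{s_+}^{t'}e^{C(t-s)}e^{\Lambda s}\epsilon(s)\,m(X(s))\,ds .$$
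The constants do not depend on $T,\Lambda,N,N_b$.

*Proof.* All velocities on the two curves are within distance one of each other. Hence $G$ and the entry values are at most $Ce^{-\theta'|v|^2}$, and $\nu\le C\langle v\rangle$. The same Gaussian bound holds for $u(s)=\Phi F(s,Z(s))$.

*Entry values.* If $s_->0$, the two entry points in phase space are at distance at most $\epsilon(s_-)+C\langle v\rangle(s_+-s_-)$. Compare the two values of $J$ first in space at time $s_-$, and then in time by (4.1). The entry values differ by at most $Ce^{-\theta'|v|^2}(I_1+I_2)$.

Now let $s_-=0$. A curve with positive entry time enters through $\gamma_-\cup\gamma_0$, where $F_0=MJ[F_0]$ by continuity. By (4.1), its entry value differs from the value of $F_0$ at its entry point by at most $Ce^{-\theta'|v|^2}I_1$. Both entry points are within $C\langle v\rangle r$ of $Z(0)$. By Lemma 2, the entry values differ by at most $Ce^{-\theta'|v|^2}(I_1+I_3)$.

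*Intervals covered by one curve.* The changes over $[s_-,s_+]$ and $[t',t]$ total at most $Ce^{-\theta'|v|^2}(s_+-s_-+t-t')$.

*The common interval.* On $(s_+,t')$,
$$\tfrac d{ds}(u-u')+\nu(Z')(u-u')=G(Z)-G(Z')-(\nu(Z)-\nu(Z'))u .$$
Use $\nu\ge0$, Lemma 5, and the bound $w(v)\le Ce^{C(t-s)}w(V(s))$ from Lemma 3(d). This gives $CI_4$. ∎

We shall use the following consequence of the definitions:
$$I_1+I_3\le\int_{s_-}^{s_+}\zeta(s)\,ds+\frac{\epsilon(0)}{\alpha(Z(0))},\qquad \zeta(s)=(1+N_b)e^{\Lambda s}+s^{-1/2}. \tag{4.2}$$
By Fubini's theorem, velocity integrals of the first term reduce to integrals over the sets $S(s)$.

## 5. The fixed point

**Proposition 7 (regularity).** For admissible $F$ and $\Lambda$ large,
$$N(\Phi F)\le C(1+N_b+\Lambda^{-1/2}N),\qquad N_b(\Phi F)\le C\big(1+\Lambda^{-1/2}(N+N_b)\big).$$
Neither $C$ nor the threshold for $\Lambda$ depends on $T,N,N_b$, and $C$ does not depend on $\Lambda$.

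*Proof.* Let $k(\tau)=\tau^{-1/2}e^{C\tau}$. For $\Lambda$ large,
$$\int_0^tk(t-s)e^{\Lambda s}ds\le C\Lambda^{-1/2}e^{\Lambda t},\qquad \int_0^tk(t-s)\zeta(s)\,ds\le C(1+\Lambda^{-1/2}N_b)e^{\Lambda t}. \tag{5.1}$$
We work on a ball $B=B(a,1)$ and put $R=\langle a\rangle$. Both families of characteristics belong to $E[F]$.

**Interior estimate.** Take $t'=t$, $x,x'\in\Omega$ and $v'=v+b$. Put $h=|x-x'|+|b|$ and $\delta=\min(d(x),d(x'))$. We may assume $h\le1/4$, since otherwise the Gaussian bound suffices. By Lemma 3(a) we can take $\epsilon(s)=Ch(1+t-s)$.

We first find a witness that is not too close to $t$. Let $v\in S(s)$, let $Y$ be the curve that enters later, and put
$$\psi(\tau)=d(Y(t-\tau)),\qquad\tau_1=t-s_+\le t-s .$$
Then $\psi(0)\ge\delta$, $\psi(\tau_1)=0$, $|\dot\psi|\le CR$ and $|\ddot\psi|\le\Gamma:=CR^2$. In particular $t-s\ge c\delta/R$. Concavity of $\psi-\Gamma\tau^2/2$ gives
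$$\psi(\tau)\le(\tau-\tau_1)\big(\Gamma\tau/2-\delta/\tau_1\big)\qquad(\tau\ge\tau_1).$$
Thus $\psi(\tau)\le0$ whenever $\tau_1\le\tau\le\tau_0:=\sqrt{2\delta/\Gamma}$. So $t-\tau$ is a witness for $\tau=\max\{\tau_1,\min(t-s,\tau_0)\}$, and
$$\frac1\tau\le\frac1{t-s}+\frac1{\tau_0}\le CR\,\delta^{-1/2}\big(1+(t-s)^{-1/2}\big).$$
Since $\epsilon(t-\tau)/\tau=Ch(1+1/\tau)$, Lemma 4(i) yields
$$\int_{S(s)}\frac{dv}{|v-a|}\le CR\,h\,\delta^{-1/2}k(t-s). \tag{5.2}$$

Next,
$$\int_B\frac{dv}{\alpha(Z(0))\,|v-a|}\le\int_B\frac{m(X(0))}{|v-a|}\,dv\le CR^{1/2}\delta^{-1/2}.$$
Indeed, $d(X(0))\ge\delta/2$ if $t\le c\delta/R$, and otherwise Lemma 3(c) applies. Together with (4.2), (5.1) and (5.2), this gives
$$\int_B\frac{I_1+I_2+I_3}{|v-a|}\,dv\le CR\,h\,\delta^{-1/2}(1+N_b)e^{\Lambda t}.$$
The factor $R$ is absorbed by $e^{-c|v|^2}$ in Lemma 6. Finally, Lemma 3(c) and (5.1) give
$$\int_B\frac{I_4}{|v-a|}\,dv\le Ch(1+N)\Lambda^{-1/2}e^{\Lambda t},$$
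with no power of $R$. This proves the first inequality.

**Boundary estimate.** Take $x,x'\in\partial\Omega$, $v'=v$ and $t'\le t$. We may assume $0<h:=t-t'+|x-x'|\le1$. Write $n=n(x)$ and $n'=n(x')$. Now $\epsilon(s)=CRh(1+t-s)$. For a large constant $C_1$, let
$$B^*=\{v\in B:\ n\cdot v\ge C_1R^2\sqrt h\}.$$
The set $B\setminus B^*$ contributes at most $CR^4e^{-\theta'|a|^2}h$ to each of the two fluxes. On $B^*$ we have $n'\cdot v\ge n\cdot v/2$, and replacing $n'\cdot v$ by $n\cdot v$ costs at most $CRe^{-\theta'|a|^2}h$. It remains to integrate Lemma 6 against $n\cdot v$ over $B^*$.

If $v\in B^*$ and $s_+>0$, Lemma 3(e) gives
$$t-s_+\ge c\,n\cdot v/R^2>h. \tag{5.3}$$
So $s_+<t'$, Lemma 6 applies, and $s_+$ is a witness. Moreover
$$\frac{\epsilon(s_+)}{t-s_+}\le\frac{\ell_0}{n\cdot v},\qquad\ell_0=CR^3h,$$
with $C$ independent of $C_1$. For $C_1$ large, Lemma 4(ii) therefore gives
$$\int_{S(s)\cap B^*}n\cdot v\,dv\le CR^3h(1+t-s).$$

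Lemma 3(e) also gives $n\cdot v\le\alpha(Z(0))+CR^2t$. Hence, by Lemma 3(c),
$$\int_{B^*}\frac{n\cdot v}{\alpha(Z(0))}\,dv\le\int_B\big(1+CR^2t\,m(X(0))\big)\,dv\le CR^2(1+t).$$
If $s_->0$ and $\tau=t-s_-$, then (5.3) gives
$$(n\cdot v)I_2\le CR^3h(1+N_b)e^{\Lambda t}\,\tau(1+\tau)e^{-\Lambda\tau}\le CR^3h(1+N_b)e^{\Lambda t}/\Lambda .$$
We treat $I_4$ as before. With (4.2) and (5.1),
$$\int_{B^*}(I_1+I_2+I_3+I_4)\,n\cdot v\,dv\le CR^3h\,e^{\Lambda t}\big(1+\Lambda^{-1/2}(N+N_b)\big).$$
Sum over a lattice of balls covering $\mathbb R^3$. The factor $1/w$ makes the sum converge, which proves the second inequality. ∎

Put $[F]=N+\Lambda^{1/4}N_b$. Proposition 7 gives $[\Phi F]\le C\Lambda^{1/4}+C\Lambda^{-1/4}[F]$. We now **fix $\Lambda$ and $N_*$, independently of $T$**, so that
$$F\text{ admissible and }[F]\le N_*\quad\Longrightarrow\quad[\Phi F]\le N_*. \tag{5.4}$$
By Lemma 2 we can also arrange $[F_0]\le N_*$, where $F_0$ is regarded as constant in time.

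For $\lambda\ge1$ define the seminorm
$$\|g\|_\lambda=\sup_{t,\,x\in\Omega}e^{-\lambda t}\|wg(t,x,\cdot)\|_{\mathcal K}+\lambda^{1/4}\sup_{t,\,y\in\partial\Omega}e^{-\lambda t}J[|g|](t,y).$$

**Proposition 8 (stability).** Let $F$ be admissible, with data $E,\nu,G,J$. Let $\tilde U$ be given by (2.1) with data $\tilde E,\tilde\nu,\tilde G,\tilde J,\tilde F_0$, where $\tilde E$ is a comparison field and $\tilde\nu\ge0$. Suppose that, everywhere,
$$\max\{|E-\tilde E|,\ \langle v\rangle^{-1}|\nu-\tilde\nu|,\ w|G-\tilde G|\}\le De^{\lambda t},\qquad|J-\tilde J|\le D_be^{\lambda t},\qquad w|F_0-\tilde F_0|\le D_0 .$$
Then
$$\|\Phi F-\tilde U\|_\lambda\le C\lambda^{1/4}D_0+C\lambda^{-1/4}(D+\lambda^{1/4}D_b).$$
Here $C$ may depend on $T$, $[F]$ and $\|\tilde E\|_\infty$, but not on $\lambda$ or $\operatorname{Lip}\tilde E$.

*Proof.* Fix $t>0$ and $x\in\bar\Omega$. If $x\in\partial\Omega$, extend all functions by zero to $n\cdot v\le0$. Let $Z'$ be the characteristic of $\tilde E$ ending at $(t,x,v)$, with entry time $s_b'$. Put
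$$h=D\int_0^te^{\lambda s}ds\le De^{\lambda t}\min(t,1/\lambda).$$
By Lemma 3(a), $|X-X'|(s)\le\frac54(t-s)h$, and we can take $\epsilon=Ch$. So Lemma 4(i) applies with witness $s_+$ and $\ell=\frac54h$. Lemma 6, (4.2) and Lemma 3(c) give
$$\|w(u(t)-u'(t))\|_{\mathcal K}\le Ch(1+t^{-1/2})\le C\lambda^{-1/2}De^{\lambda t}.$$

The values $u'(t)$ and $\tilde U$ are computed along the same curve, and $u'\le Ce^{-\theta'|v|^2}$. Subtracting the two equations (2.1) gives
$$w|u'(t)-\tilde U|\le C\big(D_0+\lambda^{-1}De^{\lambda t}+\mathbf 1_{s_b'>0}D_be^{\lambda s_b'}\big).$$
In the interior we use $e^{\lambda s_b'}\le e^{\lambda t}$. On $\gamma_+$, Lemma 3(e) gives
$$\mathbf 1_{s_b'>0}(n\cdot v)e^{\lambda s_b'}\le C\langle v\rangle^2e^{\lambda t}/\lambda .$$
The two suprema in $\|\Phi F-\tilde U\|_\lambda$ are therefore at most $C(D_0+\lambda^{-1/2}D+D_b)$ and $C(D_0+\lambda^{-1/2}D+\lambda^{-1}D_b)$. ∎

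**Proposition 9 (existence).** Let $\mathcal B$ be the set of functions with $F(0)=F_0$ that satisfy prescribed pointwise upper and lower bounds on $F$ and on $J[F]$. Assume these bounds imply $0\le F\le Ae^{-\theta|v|^2}$. Let $\mathcal S=\{F\in\mathcal B:[F]\le N_*\}$. Suppose $\mathcal S\ne\emptyset$, and suppose every $F\in\mathcal S$ has $\Phi F\in\mathcal B$ and a field satisfying (H). Then $\Phi$ has a fixed point in $\mathcal S$, and it is a weak solution.

*Proof.* By (5.4), $\Phi$ maps $\mathcal S$ into itself. For the data of two functions $F,\tilde F\in\mathcal S$, Lemma 1 and (F4) allow us to take
$$D+\lambda^{1/4}D_b\le C\|F-\tilde F\|_\lambda. \tag{5.5}$$
By Proposition 8, $\Phi$ is a contraction for $\lambda$ large. So the iterates $F^j$ have summable increments. For every $(t,x)$, they converge for almost every $v$ to $\hat F=\limsup F^j$.

Fatou's lemma and dominated convergence give $\hat F\in\mathcal S$ and $\|F^j-\hat F\|_\lambda\to0$. Hence $\|\Phi\hat F-\hat F\|_\lambda=0$. The function $F=\Phi\hat F$ thus has the same data $E,\nu,G,J$ as $\hat F$ at every point, and so $\Phi F=F$. Apply (F1). ∎

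## 6. Proofs of Theorem 1 and Corollary 3

**Existence.** Put
$$W_t=e^{(\theta_0-t)|v|^2},\qquad c_\theta=J[e^{-\theta|v|^2}],\qquad A_b=c_\theta(2A_0+1)+1,\qquad A=2A_0+2A_b+1 .$$
For $T\le\theta_0-\theta$, define $\mathcal B$ by $0\le W_tF\le A$ and $J[F]\le A_b$. Then $F_0\in\mathcal S$. By Lemma 5 and (F4), for $T$ small every $F\in\mathcal S$ satisfies (H) and $T\|E\|_\infty^2\le1$.

Since $|V(s)|^2\ge|v|^2-2|v|\|E\|_\infty(t-s)$, we have
$$W_t(v)\le2e^{-(t-s)|v|^2/2}\,W_s(V(s)).$$
Also $W_sM\le1$ and $W_sG[F]\le CA^2\langle v\rangle$. Therefore
$$0\le W_t\,\Phi F\le2A_0+2A_b\mathbf 1_{s_b>0}+CA^2\sqrt T .$$
On $\gamma_+$, the condition $s_b>0$ forces $n\cdot v\le C\langle v\rangle^2T$. Hence
$$J[\Phi F]\le c_\theta(2A_0+CA^2\sqrt T)+CA_bT .$$
For $T$ small, $\Phi F\in\mathcal B$. Proposition 9 gives a solution.

We now prove (a)–(c) for **any admissible fixed point with $[F]\le N_*$**, on a time interval of any length. Property (c) follows from $[F]\le N_*$, Lemma 5 and $m\in L^1(\Omega)$.

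**Proof of (a).** Decrease $\vartheta$ so that it is smaller than the Gaussian exponent of $\tilde F$. Then $F$ remains admissible. Let $\tilde E,\tilde\nu,\tilde G,\tilde J$ be the data of $\tilde F$. Let $T'\le T$ be maximal with $\int_0^{T'}\|E-\tilde E\|_\infty dt\le1/4$.

Work on $[0,T']$, with essential suprema in $\|\cdot\|_\lambda$. After changing the data of $\tilde F$ on null sets, the pointwise hypotheses of Proposition 8 hold, with constants satisfying (5.5).

Let $\eta_j$ be a mollifier in $x$ and put $\tilde E_j=E+\eta_j*(\tilde E-E)$. This is a comparison field, and $\|\tilde E_j-E\|_\infty\le\|\tilde E-E\|_\infty$ at each time. Let $\tilde U_j$ be given by (2.1) with data $\tilde E_j,\tilde\nu,\tilde G,\tilde J,\tilde F_0$.

The functions $\tilde U_j$ have a common Gaussian bound. Every weak-$*$ limit, taken together with the outgoing traces, solves the linear problem with field $\tilde E$. By (F2) and (F4), this limit is $\tilde F$.

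The conclusion of Proposition 8 consists of convex integral bounds, which pass to weak limits. Thus
$$\|F-\tilde F\|_\lambda\le C\lambda^{1/4}D_0+C\lambda^{-1/4}\|F-\tilde F\|_\lambda .$$
For $\lambda$ large this proves (a) on $[0,T']$. If $T'<T$, then (F4) gives $1/4\le CD_0$, and (a) on $[0,T]$ follows from the Gaussian bounds.

**Proof of (b).** We first show that
$$\int_{s_b}^tm(X(s))\,ds\le4+2t/\alpha_*. \tag{6.1}$$
Put $\psi=d(X)$. Where $\psi\ge\alpha_*^2/4$, the integrand is at most $2/\alpha_*$. Elsewhere $|\dot\psi|\ge\alpha_*/2$. So $\psi$ is strictly monotone on each component of $\{\psi<\alpha_*^2/4\}$, and each component contains an endpoint of $[s_b,t]$. There are at most two components, and each contributes at most
$$\frac2{\alpha_*}\int_0^{\alpha_*^2/4}\psi^{-1/2}d\psi=2 .$$

Now let $z\in\Omega\times\mathbb R^3$ with $\alpha_*>0$, and let $h=|z-z'|\to0$. Take $\epsilon=C(1+t)h$.

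If $X(s_b)\in\Omega$, then $s_b=s_b'=0$ for small $h$. Otherwise $\psi$ has a simple zero at $s_b$, with slope $\alpha(Z(s_b))$, and is positive on $(s_b,t]$. In that case $s_+-s_-\le C\epsilon/\alpha(Z(s_b))$ for small $h$. Hence $s_b$ and $\alpha_*$ are continuous at $z$, and $\{\alpha_*>0\}$ is open. It has full measure by (F1).

By Lemma 6 and (6.1), the pointwise Lipschitz constant of $F(t)$ is at most $Ce^{Ct}\alpha_*^{-2}$ at every point of this set. So $F(t)$ is locally Lipschitz there. Off the null set $\{X(0)\in\partial\Omega\}$ and for small $h$, the term $I_3$ occurs only with $s_+=0$. Lemma 6 then gives
$$w|\nabla_{x,v}F|\le Ce^{Ct}\Big(1+\frac1{\alpha(Z(s_b))}+\int_{s_b}^tm(X(s))\,ds\Big). \tag{6.2}$$
Together with (6.1), this proves (b) and completes the proof of Theorem 1. ∎

**Proof of Corollary 3.** (i) Let $\xi$ be the defining function in [3]. By its definition, $\alpha_{\rm Cao}$ is comparable to $\min\{1,|v\cdot\nabla\xi|+\langle v\rangle\sqrt d\}$. Hence
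$$c\langle v\rangle^{-1}\alpha\le\alpha_{\rm Cao}\le C\min(1,\langle v\rangle\alpha).$$
The first inequality gives (I) with some $\theta_0>1/4$. By the velocity lemma [3, Lemma 7] and Lemma 3(d), $\alpha_{\rm Cao}$ changes by a bounded factor along a characteristic in $\Omega$. That lemma differentiates in time only $E\cdot n|_{\partial\Omega}$, which equals $E_{\rm ext}\cdot n$. The second inequality now gives $\alpha_{\rm Cao}\le C\langle v\rangle\alpha_*$.

(ii) Choose a convex $C^2$ defining function $\xi$, for example the fourth power of a Minkowski functional of $\Omega$ minus one. Put $\psi=-\xi(X)$, which is comparable to $d(X)$ on $[s_b,t]$. Put $\eta=\dot\psi(s_b)$, which is comparable to $|n\cdot V(s_b)|$.

Convexity, $E\cdot n\ge0$ and the Lipschitz bound on $E$ give
$$-\Gamma\le\ddot\psi\le k^2\psi\quad\text{on }[s_b,t],$$
with $\Gamma=C\langle v\rangle^2$ and a constant $k$. Let $s_1=s_b+\eta/\Gamma$. Up to time $s_1$ we have $\psi\ge\eta(s-s_b)/2$. If $s_1<t$, the maximum principle gives
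$$\psi(s)\ge\frac{\eta^2}{2\Gamma}\,\frac{\sinh k(t-s)}{\sinh k(t-s_1)}\qquad(s_1\le s\le t).$$
Thus $\int_{s_b}^tm(X)\,ds\le Ce^{Ct}\langle v\rangle/\eta$. Insert this in (6.2). ∎

## 7. Proof of Theorem 2

Write $W=e^{\theta|v|^2}$, $|g|_\theta=\sup_{\mathcal D}W|g|$, and
$$Kg=Q^+(\mu,g)+Q^+(g,\mu)-\mu\,\nu[g].$$
Take $A=A_0+2$ in Section 5. If $F=\mu+g$, then $u=\Phi F-\mu$ satisfies, along characteristics,
$$\dot u+\nu[F]u=Kg+\mu\,v\cdot E+Q^+(g,g), \tag{7.1}$$
with incoming value $MJ[g]$. By Lemma 1 with exponents $(\theta,1/2)$ and by (F4),
$$W|Kg+\mu\,v\cdot E|\le C|g|_\theta,\qquad W|Q^+(g,g)|\le C\langle v\rangle|g|_\theta^2. \tag{7.2}$$

### 7.1. Decay

**Lemma 10.** Let $h$ be a weak solution on $(-\infty,0)$ of
$$\partial_th+v\cdot\nabla_xh+\nu[\mu]h-Kh=-\kappa\mu\,v\cdot\nabla\phi[h],\qquad h|_{\gamma_-}=MJ[h].$$
If $|h|\le W^{-1}$ on $\mathcal D$ and $\iint h=0$, then $h=0$.

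*Proof.* Let $f=h/\sqrt\mu$. It is bounded by a Gaussian because $\theta>1/4$. Let $P$ be the orthogonal projection in $L^2_v$ onto $\operatorname{span}\{1,v,|v|^2\}\sqrt\mu$. The linearized collision operator $L$ vanishes on this space and satisfies $\langle Lf,f\rangle\ge c\|(1-P)f\|_2^2$ [8, Chapter 3].

Put $\mathcal E=\|f\|_2^2+\kappa\|\nabla\phi\|_2^2$. The continuity equation and the vanishing of the net boundary flux give $\frac12\frac d{dt}\|\nabla\phi\|_2^2=\iint h\,v\cdot\nabla\phi$. By (F2),
$$\dot{\mathcal E}+2\langle Lf,f\rangle+\int_{\gamma_+}\frac{(h-MJ[h])^2}\mu\,n\cdot v=0 .$$
Since $\mathcal E$ is bounded, the dissipation is integrable on $(-\infty,0)$.

Consider the translates $f(t-j)$ for $t\in(-1,0)$. Their $(1-P)$ parts tend to zero in $L^2$. Their $P$ parts are relatively compact by (F3) and the Gaussian bound. So a subsequence converges strongly to $p\sqrt\mu$, where $p=a+b\cdot v+c|v|^2$ with coefficients depending on $(t,x)$.

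The corresponding traces of $h$ converge weakly, on both $\gamma_+$ and $\gamma_-$, to $MJ_\infty$ for some $J_\infty(t,x)$. Hence, in distributions on $(-1,0)\times\mathbb R^6$,
$$(\partial_t+v\cdot\nabla_x)(\mathbf 1_\Omega p)=-\kappa\mathbf 1_\Omega\,v\cdot\nabla\phi_\infty-\sqrt{2\pi}\,J_\infty\,(n\cdot v)\,dS .$$

The right side is linear in $v$. The cubic terms give $\nabla(\mathbf 1_\Omega c)=0$, so $c=0$. The quadratic terms then say that the compactly supported field $\mathbf 1_\Omega b$ has zero symmetric gradient, so $b=0$. The linear terms show that $a+\kappa\phi_\infty$ is constant in $x\in\Omega$. Since $\int a=0$ and $-\Delta\phi_\infty=a$,
$$0=\int a(a+\kappa\phi_\infty)\,dx=\|a\|_2^2+\kappa\|\nabla\phi_\infty\|_2^2 .$$
So $\mathcal E$ tends to zero along a sequence of times going to $-\infty$. As $\mathcal E$ is nonincreasing, it vanishes. ∎

**Lemma 11.** There are $T_0,a_1>0$ with the following property. Let $F=\mu+g$ be a fixed point of $\Phi$ satisfying (H) and $\iint g=0$. If $t\ge T_0$ and $\sup_{[t-T_0,t]}|g|_\theta\le a_1$, then
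$$|g(t)|_\theta\le\tfrac14\sup_{[t-T_0,t]}|g|_\theta .$$

*Proof.* Suppose not. After shifting time, there are solutions $g_k$ on $[-k,0]$ with $0<a_k:=\sup|g_k|_\theta\le1/k$, such that $h_k=g_k/a_k$ has $|h_k(0)|_\theta>1/4$. Their fields are $O(a_k)$. Every weak-$*$ limit of $h_k$, taken with the outgoing traces, satisfies the hypotheses of Lemma 10. Thus $h_k\rightharpoonup0$.

*Step 1: the sources tend to zero in $L^1$.* By the representation behind (2.3), the gain part of $Kh$ is $\int k_1(v,p)h(v+p)\,dp$, where $k_1$ is continuous in $v$ and $0\le k_1\le C/|p|$. So the kernel of $K$ depends continuously on $v$ as an element of $L^1(W^{-1}du)$. By compactness of $\{|v|\le R\}$, for all $R,\eta>0$ there are finitely many $\psi_i\in C_c^\infty$ with
$$\sup_{|v|\le R}|Kh|\le\eta+\max_i\Big|\int h\psi_i\,du\Big|\qquad\text{whenever }|h|\le W^{-1}. \tag{7.3}$$
Put $H_k=W|Kh_k|+|\nabla\phi[h_k]|$, which is uniformly bounded. By (F3), (7.3) and the Poisson equation, for all $L,R$,
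$$\sup_{|v|\le R}H_k\to0\quad\text{in }L^1((-L,0)\times\Omega). \tag{7.4}$$

*Step 2: integration along characteristics.* For large $k$ we have $\nu[\mu+g_k]\ge2c>0$. By Lemma 3(d), $W$ and $M$ change along a characteristic by at most a factor $e^{Ca_k(1+t-s)}$. Integrate (7.1) from $\hat s=\max(s_b,-k)$. For fixed $L$, uniformly on $[-L,0]\times\mathcal D$,
$$W|h_k|\le(1+o(1))\mathbf 1_{s_b>-k}\,WM\,e^{-c(t-s_b)}|J[h_k](s_b,X(s_b))|+CY_k+o(1), \tag{7.5}$$
where
$$Y_k=\int_{\hat s}^te^{-c(t-s)}H_k(s,Z(s))\,ds .$$
The last $o(1)$ contains the contribution of time $-k$ and the quadratic term. The latter is $O(a_k)$ by (7.2) and Lemma 3(d).

We claim that
$$\sup_{t\in[-L,0],\ x\in\bar\Omega}\int\langle v\rangle W^{-1}Y_k\,dv\to0, \tag{7.6}$$
the integral being over $v$ with $(x,v)\in\mathcal D$. The regions $|v|>R$, $t-s>R$ and $t-s<1/R$ contribute an amount tending to zero as $R\to\infty$, uniformly in $k$. On the remaining region, change variables $v\mapsto X(s;v)$ by Lemma 3(b) and apply (7.4).

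*Step 3: the flux.* Let
$$j(L)=\limsup_k\sup_{[-L,0]\times\partial\Omega}|J[h_k]|,\qquad j=\sup_Lj(L)<\infty .$$
Integrate (7.5) against $W^{-1}n\cdot v$ over outgoing velocities. Lemma 3(e) and (7.6) give, for every $R$,
$$j(L)\le\varrho\,j(L+R)+Ce^{-cR},\qquad \varrho=\int_{v_1>0}Me^{-c'v_1/\langle v\rangle^2}v_1\,dv<1 .$$
Hence $j\le\varrho j$, and so $j=0$.

*Step 4: conclusion.* By (7.5) and (7.6), $\int|h_k|\,dv\to0$ uniformly on $[-L,0]\times\Omega$ for every $L$. By (7.3) and (F4), $H_k\to0$ uniformly for bounded $t$ and $v$. So $Y_k(0,\cdot)\to0$ uniformly for $|v|\le R$.

For $|v|>R$ with $R$ large, Lemma 3(d) gives $t-\hat s\le C/R$, and hence $Y_k\le C/R$. Now (7.5) gives $|h_k(0)|_\theta\to0$, a contradiction. ∎

### 7.2. Extension by a fixed time step

Let $F=\mu+g\ge0$ be a fixed point on $[0,T]$ with $[F]\le N_*$. We allow $T=0$. Put $a=|g(T)|_\theta$. For $\tau\le1$, let $\mathcal B$ consist of the nonnegative functions $F'=\mu+g'$ on $[0,T+\tau]$ that equal $F$ on $[0,T]$ and satisfy
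$$|g'(t)|_\theta\le C_0a,\qquad|J[g'](t)|\le C_ba\qquad(T<t\le T+\tau).$$

Suppose $F'\in\mathcal S$ has a field that is bounded by $1$ and satisfies (H). Then $\Phi F'\ge0$, and $\Phi F'=F$ on $[0,T]$. For $t>T$, integrate (7.1) from $\max(s_b,T)$. By (7.2) and Lemma 3(d),(e), the function $u=\Phi F'-\mu$ satisfies
$$W|u|\le C_2a\,(1+C_b\mathbf 1_{s_b>T}+\tau C_0+C_0^2a),\qquad|J[u]|\le C_2a\,(1+\tau C_b+\tau C_0+C_0^2a).$$
Here $C_2\ge1+J[W^{-1}]$ is independent of $T,\tau,C_0,C_b$.

Fix $C_b=2C_2$ and $C_0=C_2(2+C_b)$. Then fix $\tau,a_0>0$ with
$$\tau(C_b+C_0)+C_0^2a_0\le1 .$$
If $a\le a_0$, then $\Phi F'\in\mathcal B$. Also $F(\min(t,T))$ belongs to $\mathcal S$, so $\mathcal S\neq\emptyset$.

### 7.3. Induction

We may assume $\varepsilon>0$. Lemma 11 remains true if $T_0$ is increased, so take $T_0=k_0\tau$ with $k_0\in\mathbb N$. Put
$$\Theta(t)=2C_0^{k_0}\varepsilon\,2^{-t/T_0}.$$
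We show by induction on $k$ that there is a fixed point on $[0,k\tau]$ with $[F]\le N_*$ and $|g(t)|_\theta\le\Theta(t)$. For $k\le k_0$ we also require $|g(t)|_\theta\le C_0^k\varepsilon$. The case $k=0$ is the hypothesis.

Assume the claim for $k$, and use the set $\mathcal B$ of §7.2 with $T=k\tau$. Every $F'\in\mathcal S$ has $|g'(t)|_\theta\le2C_0\Theta(t)$. By (F4) and Lemma 5,
$$\|E[F'](t)\|_\infty+\operatorname{Lip}E[F'](t)\le C\Theta(t)+C_\sigma\Theta(t)^{1-\sigma}\big((1+N_*)e^{\Lambda t}\big)^\sigma .$$
Fix $\sigma$ so small that the right side decays exponentially in $t$. For $\varepsilon_0$ small, independently of $k$, we then have all of the following:

- the field $E[F']$ is bounded by $1$ and satisfies (H);
- $F'\le AW^{-1}$;
- $2C_0\Theta\le\min(a_0,a_1)$.

By §7.2 and Proposition 9, $F$ extends to a fixed point on $[0,(k+1)\tau]$ with $[F]\le N_*$.

If $k+1\le k_0$, the definition of $\mathcal B$ gives $|g(t)|_\theta\le C_0^{k+1}\varepsilon\le\Theta(t)$.

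Otherwise let $Y=\sup_{t\le(k+1)\tau}|g(t)|_\theta/\Theta(t)$, which is finite. The weak formulation conserves mass, so Lemma 11 applies for $t\ge T_0$. Since $\Theta(t-T_0)=2\Theta(t)$, it gives $Y\le\max(1,Y/2)$. Thus $Y\le1$, which closes the induction.

We obtain a global solution with $|F(t)-\mu|_\theta\le\Theta(t)$. It is admissible on every interval, with the same $\Lambda$ and $N_*$. Properties (a)–(c) follow from Section 6. ∎
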